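\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\key}{\mathrm{key}}

\begin{document}

\title{$O(n^2)$-Time and Almost-Linear-Time Algorithms\\ for Online Topological Ordering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give two algorithms that keep an $n$-vertex directed acyclic graph topologically ordered under $m$ edge insertions. The first takes $O(n^2)$ expected time in total. This is optimal for dense graphs and improves the $O(n^2\log n)$ bound of Bender, Fineman, Gilbert, and Tarjan. The second is deterministic, takes $O((n+m)^{1+\epsilon})$ time for any fixed $\epsilon>0$, and compares two vertices in constant time. It improves the $\tilde O(m^{4/3})$ bound of Bhattacharya and Kulkarni.
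\end{abstract}

\section{Introduction}

A linear order $T$ on the vertices of a directed acyclic graph (DAG) $G$ is topological if every edge leads from an earlier vertex to a later one. In online topological ordering, $G$ starts with $n$ vertices and no edges, and then $m$ edges arrive one by one without creating a cycle. After each arrival we must hold a topological order and be able to tell which of two given vertices comes first. We obtain two results, both on a RAM with $O(\log n)$-bit words.

\begin{enumerate}
\item A randomized algorithm with $O(n^2)$ expected total time (Theorem~\ref{thm:dense}). It stores the order as a list, compares vertices in $O(1)$ time, and is always correct. The time bound holds for every edge sequence chosen independently of the random bits.
\item A deterministic algorithm with $O((n+m)^{1+\epsilon})$ total time and $O(1)$ time per comparison, or with $(n+m)^{1+o(1)}$ total time and $O(\log n)$ time per comparison (Theorem~\ref{thm:sparse}). Here the order is given by vertex labels that are evaluated on request.
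\end{enumerate}

Sections~\ref{sec:alg}--\ref{sec:disc} treat the first algorithm and Section~\ref{sec:sparse} the second.

\subsection{Related Work}

Marchetti-Spaccamela et al.~\cite{MNR} handled $m$ insertions in $O(mn)$ time, and Katriel and Bodlaender~\cite{KB} in $\tilde O(m^{3/2})$ time.\footnote{$\tilde O$ suppresses polylogarithmic factors.} For dense graphs, Ajwani et al.~\cite{AFM} reached $O(n^{2.75})$. Liu and Chao~\cite{LC} lowered this to $\tilde O(n^{2.5})$, and Haeupler et al.~\cite{HKMST} proved the bounds $O(n^{2.5})$ and $O(m^{3/2})$. Bender et al.~\cite{BFGT} obtained $O(n^2\log n)$ and $O(m\min\{m^{1/2},n^{2/3}\})$. By random sampling, Bernstein and Chechik~\cite{BC} achieved $\tilde O(m\sqrt n)$ expected time, and Bhattacharya and Kulkarni~\cite{BK} achieved $\tilde O(m^{4/3})$. As far as we know, the best previous bound is the smaller of $O(n^2\log n)$ and $\tilde O(m^{4/3})$.

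Chen et al.~\cite{CKLMP} used an interior point method to detect the first cycle of a growing graph in $m^{1+o(1)}$ time; see \cite{KMPS} for a faster version. They remark that they do not know how to maintain a topological order with their techniques. Y.~P.~Liu~\cite{Liu} extended the method to approximate shortest paths, using dual vertex potentials that exist but are not available to his algorithm. Our second algorithm makes such potentials available.

\section{Algorithm}\label{sec:alg}

We write $u\reach v$ if there is a path, possibly of length zero, from $u$ to $v$. Then $u$ is an \emph{ancestor} of $v$, $v$ is a \emph{descendant} of $u$, and the two are \emph{related}.

A \emph{process} on the ground set $[1..N]$ is a DAG $\Gamma$ that starts without vertices and changes in steps. A step first deletes some vertices with their edges. It then inserts some vertices, possibly ones just deleted, and some edges. We require:
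\begin{quote}
$(*)$ A step that deletes neither end of a directed path deletes no vertex of that path.
\end{quote}
In a process, $R(v)$ is the set of vertices currently related to $v$, and $\Delta(v)=|R(v)|$.

The algorithm is a tree of instances of two kinds. A \emph{box} of size $N$ has $N$ vertices, called slots, and receives edge insertions. A \emph{filter} receives the steps of a process. Every instance has a \emph{scale} $\tau$ and uses its own random bits. The root is a box of size $n$ that receives the edges of $G$. The constants $K\ge4$, $L_0$, and $L_1$ are fixed in Section~\ref{sec:disc}. Figure~\ref{fig:alg} summarizes the construction.

\medskip\noindent\textbf{Splitting a process.}
Both kinds of instance use the procedure $\textsc{Split}(\Gamma,\tau,L,B)$, where $1\le\tau\le B$. At the start it picks $i$ uniformly from $\{L+1,\dots,2L\}$, sets $p=\min\{1,2^i/\tau\}$, and makes each element of the ground set a \emph{center} independently with probability $p$. For $v$ in $\Gamma$ it maintains
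\[
\key(v)=\begin{cases}
\max\{c: c\text{ is a center},\ c\reach v\}&\text{if there is such a }c,\\
-\max\{c: c\text{ is a center},\ v\reach c\}&\text{otherwise, if there is such a }c,\\
0&\text{if $R(v)$ contains no center.}
\end{cases}
\]

Every center $c$ owns a child box, initially of size $\lceil B\rceil$. After each step, every vertex of $R(c)$ that has no slot in this box is given one, and the box receives the edges of $\Gamma$ inside $R(c)$ that it lacks. Slots and edges are never taken back, so a vertex that returns to $R(c)$ finds its old slot. If a step needs more slots than are free, the box is abandoned. A new box of size $2\Delta(c)+\lceil\tau\rceil$ replaces it and receives $R(c)$ with its edges.

Let $\Gamma'$ be the subgraph of $\Gamma$ induced by the vertices of key $0$. A step of $\Gamma'$ deletes those of its vertices that $\Gamma$ deletes or whose key becomes nonzero, and then inserts whatever is missing. If $p<1$, the nonempty steps of $\Gamma'$ go to a child filter of scale $1/p$. If $p=1$, then $\Gamma'$ is always empty and there is no such child.

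\medskip\noindent\textbf{Filters and boxes.}
A filter of scale $\tau$ runs $\textsc{Split}(\Gamma,\tau,L_0,\tau)$ on its input $\Gamma$.

A box of size $N$ has scale $\tau=N/K$. If $N>K$, it draws $K$ independent uniform slots $s_1,\dots,s_K$, called \emph{samples}. The \emph{signature} of a slot $v$ is the pair of sets
\[
S^-(v)=\{j:s_j\reach v\},\qquad S^+(v)=\{j:v\reach s_j\},
\]
taken in the graph of the box. Let $\Gamma$ consist of all slots and of the edges whose ends have equal signatures. Its first step inserts all slots. Each edge insertion then causes one step, in which the slots whose signatures change are deleted and inserted again. The box runs $\textsc{Split}(\Gamma,\tau,L_1,\tau K^{1/3})$. It gives $v$ two keys: first $|S^-(v)|-|S^+(v)|$, and then $\key(v)$.

Boxes of size at most $K$, and all instances at depth $\lceil3\log_2n\rceil$, are \emph{leaves}. A leaf has no children. It sorts its graph topologically after every change and uses the ranks as keys.

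\medskip\noindent\textbf{The order.}
The \emph{label} of a vertex $v$ of $G$ is the sequence of its keys along a path from the root to a leaf. The path goes to the current box of $c$ if $\key(v)=\pm c$, and to the child filter if $\key(v)=0$. The order $T$ is the lexicographic order of the labels.

\begin{figure}[ht]
\hrule\smallskip
\begin{tabbing}
\hspace*{1.5em}\=\kill
$\textsc{Box}(N)$\\
1\> draw $K$ samples, set $\tau:=N/K$, and maintain the signatures\\
2\> run $\textsc{Split}(\Gamma,\tau,L_1,\tau K^{1/3})$ on the edges between equal signatures\\[1ex]
$\textsc{Filter}(\Gamma,\tau)$\\
1\> run $\textsc{Split}(\Gamma,\tau,L_0,\tau)$\\[1ex]
$\textsc{Split}(\Gamma,\tau,L,B)$\\
1\> draw $p$ and the centers, and maintain the keys\\
2\> for each center $c$, keep $R(c)$ in a box, starting with $\textsc{Box}(\lceil B\rceil)$\\
3\> \textbf{if} $p<1$ \textbf{then} run $\textsc{Filter}(\Gamma',1/p)$ on the vertices of key $0$
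\end{tabbing}
\hrule
\caption{The instances other than leaves.}\label{fig:alg}
\end{figure}

\medskip\noindent\textbf{The idea behind the algorithm.}
Signatures are due to Bernstein and Chechik~\cite{BC}, and labels built from random ancestors were used by Cohen et al.~\cite{CFKR}. A slot may change its signature $K$ times and meet $N/K$ related slots each time. Recursing separately on every signature therefore need not reduce the total work. However, as Bernstein and Chechik discovered, few \emph{distinct} related pairs ever meet. We exploit this by letting the box of a center survive changes of signature. The filters deal with vertices that are related to no center, and the random choice of $p$ makes it cheap for vertices to enter and leave them. As a result, the expected work halves from one depth to the next.

\section{Data Structures}\label{sec:ds}

\subsection{Main Data Structures}

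The vertices of $G$ are stored with their labels in a balanced search tree with subtree sizes. They are also stored, in the same order, in an ordered list of Dietz and Sleator~\cite{DS}, which supports insertion, deletion, and comparison in $O(1)$ time. Thus a comparison takes $O(1)$ time, and the rank $T(v)$ or the vertex $T^{-1}(i)$ is found in $O(\log n)$ time.

A \emph{mark} is issued whenever an instance sets or changes a key or assigns a slot. By following parent pointers we find the vertex of $G$ concerned, if there is one. Only marked vertices can change their labels. At the end of an insertion into $G$ we remove all marked vertices from the tree and the list, recompute their labels, and put them back. Labels have length $O(\log n)$, so this takes $O(\log^2n)$ time per mark.

\subsection{Auxiliary Data Structures}\label{sec:aux}

A box keeps an adjacency matrix and extends the sets of ancestors and descendants of its samples by graph search. A slot changes its signature at most $K$ times, and each change costs $O(N)$. So the steps of $\Gamma$ are produced in $O(N^2)$ total time.

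\textsc{Split} keeps adjacency lists and a hash table of the edges. Each center has hash tables of its ancestors and of its descendants, cross-linked with lists that give each vertex its related centers. By $(*)$, deletions do not change reachability among the remaining vertices. We therefore only remove the entries that involve deleted vertices, and recompute the affected keys from the lists. For a new edge $(u,v)$ we go through the lists of $u$ and $v$ and extend the tables of these centers by graph search.

Apart from $O(1)$ time per inserted vertex or edge, the expected work is as follows. It includes preparing the input of the children.
\begin{enumerate}
\item[a.] When a vertex $v$ enters or leaves a table of a center, we scan the edges and lists of $v$ in $O(\Delta(v))$ time. Here $\Delta(v)$ is taken after the step for entering, and before the step for leaving.
\item[b.] For a new edge $(u,v)$ we spend $O(1)$ time on each center that is in $R(u)\cup R(v)$ after the step.
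\item[c.] Creating and filling a box of size $k$ takes $O(k^2)$ time.
\end{enumerate}

\section{Correctness}

\begin{lemma}\label{lem:mono}
In \textsc{Split}, $u\reach v$ implies $\key(u)\le\key(v)$. The graph $\Gamma'$ is a process, and two of its vertices are related in $\Gamma'$ if and only if they are related in $\Gamma$.
\end{lemma}
\begin{proof}
If $\key(u)>0$, then the center $\key(u)$ is an ancestor of $v$, so $\key(v)\ge\key(u)$. If $\key(v)<0$, then no center is an ancestor of $u$ and the center $-\key(v)$ is a descendant of $u$, so $\key(u)\le\key(v)$. In the remaining case $\key(u)\le0\le\key(v)$.

Hence a path of $\Gamma$ whose ends have key $0$ lies in $\Gamma'$. If the ends of a path of $\Gamma'$ survive a step of $\Gamma'$, then the path survives in $\Gamma$ by $(*)$, and all its keys remain $0$.
\end{proof}

\begin{lemma}\label{lem:sig}
In a box, the first key strictly increases along every edge that is not in $\Gamma$. The graph $\Gamma$ is a process.
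\end{lemma}
\begin{proof}
If $u\reach v$, then $S^-(u)\subseteq S^-(v)$ and $S^+(u)\supseteq S^+(v)$. This proves the first claim. It also shows that if the ends of a path of $\Gamma$ keep their common signature, then so do its inner vertices.
\end{proof}

\begin{theorem}\label{thm:correct}
After every insertion, $T$ is a topological order of $G$.
\end{theorem}
\begin{proof}
Every edge in an instance is a copy of an edge of $G$, so all graphs are acyclic. We show by induction from the leaves that the labels starting at an instance are distinct and increase along its edges. This is clear at a leaf.

In any other instance, two vertices with equal keys continue in the same child, so their labels are distinct. Let $(u,v)$ be an edge. If the keys of $u$ and $v$ differ, they are in the right order by Lemmas~\ref{lem:mono} and~\ref{lem:sig}. Otherwise the edge is in $\Gamma$. It then lies in $\Gamma'$ if $\key(u)=0$, and inside $R(c)$ if $\key(u)=\pm c$. In both cases the child in which the labels continue contains the edge.
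\end{proof}

\section{Runtime}

The input of an instance is determined by the edge sequence of $G$ and by the random bits of the instances above it. We may therefore regard this input as fixed when we analyze the instance. For the analysis, every process ends with an extra step that deletes all vertices.

\subsection{Properties}

In this subsection, hidden constants and the constants $c_1,c_2,c_3$ do not depend on $K$, $L_0$, or $L_1$.

Consider a step of a process and an ordered pair $(v,x)$, where $x=v$ is allowed.
\begin{itemize}
\item The pair has a \emph{closing event} if it is related before the step and the step deletes $v$ or $x$. The \emph{size} of the event is $\Delta(v)$ before the step.
\item The pair has an \emph{opening event} if it is related after the step, and either it was not related just after the deletions or the step inserts an edge between $v$ and $x$. The size is $\Delta(v)$ after the step.
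\end{itemize}
Let $P_v$ be the number and $Q_v$ the total size of the events of the pairs $(v,\cdot)$. Put $P=\sum_vP_v$ and $Q=\sum_vQ_v$. The \emph{potential} of the process at scale $\tau$ is
\[
\Psi=N\tau+\sum_{\text{deletions of a vertex }v}\sqrt{\tau\Delta(v)}+\frac Q\tau ,
\]
where $\Delta(v)$ is taken before the deleting step.

\begin{lemma}\label{lem:P}
We have $P\le6\Psi$. The process makes at most $P$ edge insertions and at most $\Psi/\sqrt\tau$ vertex insertions.
\end{lemma}
\begin{proof}
By $(*)$, a related pair stays related until it closes. In this period it has at most two opening events, since it receives at most one edge. Deleting $v$ closes at most $2\Delta(v)$ ordered pairs. Thus $P\le6\sum\Delta(v)$, summed over deletions. Now $\Delta\le\sqrt{\tau\Delta}+\Delta^2/\tau$. Also $\sum\Delta(v)^2\le Q$, because deleting $v$ causes $\Delta(v)$ events $(v,\cdot)$ of size $\Delta(v)$. This gives $P\le6\Psi$.

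Every edge insertion causes an event. Every vertex insertion is followed by a deletion, which adds at least $\sqrt\tau$ to $\Psi$.
\end{proof}

\begin{lemma}\label{lem:filter}
In $\textsc{Split}(\Gamma,\tau,L,B)$, let $\Psi'$ be the potential of $\Gamma'$ at scale $1/p$, or $0$ if $p=1$. Then $\Ex\Psi'\le c_1\Psi/L$.
\end{lemma}
\begin{proof}
Say that $v$ \emph{flips} in a step if $\Gamma$ neither deletes nor inserts $v$, and $v$ is in $\Gamma'$ on exactly one side of the step (before or after). A deletion in $\Gamma'$ is a deletion in $\Gamma$ or a flip. By Lemma~\ref{lem:mono}, an event $(v,x)$ of $\Gamma'$ is an event of the same kind in $\Gamma$, unless $v$ or $x$ flips. Below, $R$ and $\Delta$ refer to $\Gamma$; they bound their counterparts in $\Gamma'$. Fix $p<1$. We divide $\Psi'$ into three parts.

First, $1/p\le2^{-L}\tau$. So the term $N/p$ and the deletions inherited from $\Gamma$ contribute at most $2^{-L/2}\Psi$.

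Second, consider an event $(v,x)$ of $\Gamma$, and let $a$ be $p$ times its size. At the moment when the size is measured, $v$ is in $\Gamma'$ with probability at most $e^{-a}$. So the inherited event contributes at most $ae^{-a}$ in expectation.

Third, suppose that $v$ flips. Then some center $c$ is related to $v$ on one side of the step, and not on the side where $v$ is in $\Gamma'$. Hence $(v,c)$ has an event in $\Gamma$, and we charge the flip to it. Now fix an event $(v,c)$ of $\Gamma$ such that $v$ is present on both sides and is related to $c$ on only one. Evaluate $R$ and $\Delta$ on the other side, and put $a=p\Delta(v)$ and $a_x=p\max\{\Delta(v),\Delta(x)\}$. The vertex $c$ is a center with probability $p$. Given this, $v$ is in $\Gamma'$ on that side with probability at most $e^{-a}$, and both $v$ and $x$ are with probability at most $e^{-a_x}$. The flip contributes at most $\sqrt{\Delta(v)/p}$ as a deletion, and at most $2a_x$ through the events $(v,x)$ and $(x,v)$. The expected charge is therefore at most
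\[
p\Bigl(\frac{\sqrt a}{p}\,e^{-a}+\sum_{x\in R(v)}2a_xe^{-a_x}\Bigr)\le\sqrt a\,e^{-a}+2ae^{-a/2},
\]
where we used $a_xe^{-a_x}\le e^{-a_x/2}\le e^{-a/2}$.

Finally, we average over $p$. For a fixed event, each of the numbers $a$ above doubles when $i$ grows by one. The functions $ae^{-a}$, $\sqrt a\,e^{-a}$, and $ae^{-a/2}$ have sum $O(1)$ over any doubling sequence. Since $i$ is uniform on $L$ values, each event of $\Gamma$ contributes $O(1/L)$ in expectation. Thus $\Ex\Psi'\le2^{-L/2}\Psi+O(P/L)$, and Lemma~\ref{lem:P} completes the proof.
\end{proof}

Let $X_c$ be the set of vertices that are ever related to $c$ in $\Gamma$. Call $c$ \emph{heavy} if $|X_c|>B$. Let $Z$ be the sum of the squared sizes of all child boxes that \textsc{Split} ever creates.

\begin{lemma}\label{lem:boxes}
For a fixed process $\Gamma$,
\[
\Ex Z\le\frac{4^L}{\tau}\Bigl(4NB^2+32\sum_{c\ \mathrm{heavy}}(Q_c+\tau P_c)\Bigr).
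\]
In particular, $\Ex Z\le224\cdot4^{L_0}\Psi$ in a filter.
\end{lemma}
\begin{proof}
A vertex $c$ is a center with probability at most $4^L/\tau$, and the sizes of its boxes are then determined by $\Gamma$. The first box contributes at most $4B^2$, and it is replaced only if $c$ is heavy. A later box, created when $\Delta(c)=\Delta$, contributes at most $8\Delta^2+8\tau^2$.

Every box starts with at least $\tau$ free slots, and every further demand for a slot comes with an opening event $(c,\cdot)$. So there are at most $P_c/\tau$ replacements, and the terms $8\tau^2$ sum to at most $8\tau P_c$.

For a later box, list the events $(c,\cdot)$ in the steps after its creation, up to and including the step that replaces it or the final step. Within a step, list the closing events first. There are at least $\Delta$ events: either more than $\Delta$ slots are demanded, or all the $\Delta$ initial pairs close. Each of the first $\lceil\Delta/2\rceil$ events is preceded by fewer than $\Delta/2$ closing events, so its size exceeds $\Delta/2$. The list thus has total size at least $\Delta^2/4$. The lists of different boxes are disjoint, so the terms $8\Delta^2$ sum to at most $32Q_c$.

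The last claim follows from $B=\tau$ and $P\le6\Psi$.
\end{proof}

We turn to boxes. Let $\sigma$ be a topological order of the final graph of the box. For a set $Y$ of slots, call two distinct related members \emph{twins} if every other member is an ancestor of both or of neither, and a descendant of both or of neither. The next lemma is a variant of the bound on sometime-similar pairs in \cite{BC}.

\begin{lemma}\label{lem:twins}
If $|Y|=k$, then at most $k\lceil\log_2k\rceil$ pairs are ever twins in $Y$.
\end{lemma}
\begin{proof}
Cut $Y$ into a first and a second half according to $\sigma$. By induction it suffices to show that at most $k$ pairs that are ever twins cross the cut. For each such pair $(u,v)$, with $u$ in the first half, fix a time $t(u,v)$ at which they are twins.

Suppose that there are two other such pairs $(u',v)$ and $(u,v')$, both with times at least $t(u,v)$. Since $u\reach v$, we have $u\reach u'$ at time $t(u',v)$, and $v'\reach v$ at time $t(u,v')$. At the later of these two times both relations hold, and the twin property gives $v'\reach u'$. This contradicts $\sigma$. So every crossing pair is strictly the latest one at one of its two ends, and there are at most $k$ of them.
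\end{proof}

\begin{corollary}\label{cor:X}
In a box, $\Ex\sum_c|X_c|=O(N\tau\log K)$.
\end{corollary}
\begin{proof}
Draw two more independent uniform slots $u$ and $v$, and let $Y$ be the set of values of all $K+2$ draws. Suppose that $u\ne v$ and $v\in X_u$. At some time $u$ and $v$ are related and have equal signatures. Then no sample equals $u$ or $v$, and they are twins in $Y$. By Lemma~\ref{lem:twins}, only $O(K\log K)$ pairs of draws consist of two values that are drawn once each and are ever twins. By symmetry, the last two draws form such a pair with probability $O(\log K/K)$. The expected sum is thus $N+O(N^2\log K/K)$, and $\tau=N/K\ge1$.
\end{proof}

\begin{theorem}\label{thm:box}
In a box of size $N$ that is not a leaf, $\Ex\Psi\le c_2N^2$ and $\Ex Z\le c_34^{L_1}K^{-1/7}N^2$.
\end{theorem}
\begin{proof}
A \emph{life} of a slot $v$ lasts from an insertion of $v$ into $\Gamma$ to its next deletion. Each slot has at most $K+1$ lives. Consider the graph of the box just before a life ends. Let $g^-$ be the number of proper ancestors of $v$ that follow, in $\sigma$, all sampled proper ancestors of $v$. Let $g^+$ be the number of proper descendants that precede all sampled proper descendants. Put $g=1+g^-+g^+$.

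The signature of $v$ is constant during the life. If a proper ancestor $x$ has this signature, then $x$ is not a sample and every sampled proper ancestor of $v$ reaches $x$. So $x$ is counted in $g^-$. The same holds for descendants, and hence at most $g$ slots are ever related to $v$ in $\Gamma$ during the life. Signatures only grow, so each of these slots has the signature of $v$ in only one of its own lives, and causes at most three events $(v,\cdot)$. The life therefore adds at most $3g$ to $P_v$, at most $3g^2$ to $Q_v$, and at most $\sqrt{\tau g}$ to the sum over deletions.

A life of $v$ ends in the final step, or in the step in which $v$ becomes related to some $s_j$. Fix $j$ and condition on $s_j$. This step is then determined. If $g^-\ge h$ just before it, then the other $K-1$ samples miss the $h$ last proper ancestors of $v$. This has probability at most $(1-h/N)^{K-1}\le e^{-h/(2\tau)}$. The same bound holds for $g^+$ and for the final step. Summing over $v$ and the $K+1$ ways of ending, we get
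\begin{equation}\label{eq:mom}
\Ex\sum_{\text{lives}}g^r=O(NK\tau^r)\qquad(0\le r\le4).
\end{equation}
It follows that $\Ex\Psi=O(NK\tau)=O(N^2)$.

Since $B=\tau K^{1/3}$, Corollary~\ref{cor:X} shows that the expected number of heavy slots is $O(NK^{-1/3}\log K)$. They have $O(NK^{2/3}\log K)$ lives in expectation. The Cauchy--Schwarz inequality and (\ref{eq:mom}) give
\[
\Ex\sum_{c\ \mathrm{heavy}}(Q_c+\tau P_c)=O\Bigl(\sqrt{NK^{2/3}\log K}\,\sqrt{NK\tau^4}\Bigr)=O(N^2\tau K^{-1/7}).
\]
Also $NB^2=N^2\tau K^{-1/3}$. The centers are independent of the samples, so Lemma~\ref{lem:boxes} yields the bound on $\Ex Z$.
\end{proof}

\subsection{Runtime Analysis}

From now on $K$, $L_0$, and $L_1$ count as constants. Let $\omega=1000\cdot4^{L_0}$. The \emph{weight} of a box of size $N$ is $N^2$. The weight of a filter is $\omega\Psi$, where $\Psi$ is the potential of its input at its scale.

\begin{lemma}\label{lem:local}
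An instance of weight $w$ and scale $\tau$ that is not a leaf takes $O(w)$ expected time, excluding the work inside its children. It issues $O(w/\sqrt\tau)$ marks in expectation.
\end{lemma}
\begin{proof}
Fix $\Gamma$ and $p$. Each piece of work of type (a) in Section~\ref{sec:aux} is proportional to the size of an event $(v,c)$, and is done only if $c$ is a center. Work of type (b) has expectation $O(p)$ times the sizes of the events $(u,v)$ and $(v,u)$. Work of type (c) totals $O(Z)$. Since $p=O(1/\tau)$, \textsc{Split} takes expected time $O(N+P+Q/\tau+\Ex Z)=O(\Psi+\Ex Z)$.

A key is set or changed only at a vertex insertion or at an event $(v,c)$ with $c$ a center. These number at most $\Psi/\sqrt\tau+O(P/\tau)$ in expectation. Child boxes have size at least $\tau$, so at most $Z/\tau$ slots are assigned. Finally, $\Ex(\Psi+Z)=O(w)$ by Lemma~\ref{lem:boxes} and Theorem~\ref{thm:box}.
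\end{proof}

\begin{theorem}\label{thm:total}
Suppose that the children of every instance have expected total weight at most half its own weight. Then the algorithm takes $O(n^2)$ expected time.
\end{theorem}
\begin{proof}
The expected total weight at depth $j$, including abandoned instances, is at most $2^{-j}n^2$. A box of size at most $K$ takes $O(1)$ time and issues $O(1)$ marks. By Lemma~\ref{lem:local}, the instances above the maximum depth thus take $O(n^2)$ expected time.

We always have $\Delta(c)\le n$, so by induction all ground sets have size at most $4n$. An instance of weight $w$ at the maximum depth undergoes $O(w)$ changes, each costing $O(n^2)$ time and $O(n)$ marks. The expected weight at that depth is at most $1/n$, so these costs are negligible.

It remains to count the other marks. Let $C=\max\{K,4^{L_0},4^{L_1}\}$. The scale of a child is at least $1/C$ times that of its parent, so scales at depth $j$ are at least $n/C^{j+1}$. Put $j_0=\frac12\log_Cn-1$. At depths up to $j_0$ the scales are at least $\sqrt n$, and these depths issue $O(n^{7/4})$ marks in expectation. The greater depths issue $O(2^{-j_0}n^2)$. Both bounds are $n^{2-\Omega(1)}$, so at $O(\log^2n)$ time per mark the marks cost $o(n^2)$.
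\end{proof}

\section{Further Discussion}\label{sec:disc}

We now choose the constants so that the hypothesis of Theorem~\ref{thm:total} holds.

First take $L_0\ge4c_1$, which also fixes $\omega$. By Lemmas~\ref{lem:filter} and~\ref{lem:boxes}, the children of a filter have expected weight at most
\[
\omega c_1\Psi/L_0+224\cdot4^{L_0}\Psi\le\omega\Psi/2.
\]
Next take $L_1\ge4\omega c_1c_2$, and then take $K$ so large that $c_34^{L_1}K^{-1/7}\le1/4$. By Lemma~\ref{lem:filter} and Theorem~\ref{thm:box}, the children of a box have expected weight at most
\[
\omega c_1c_2N^2/L_1+c_34^{L_1}K^{-1/7}N^2\le N^2/2.
\]
Together with Theorem~\ref{thm:correct}, this proves our first result.

\begin{theorem}\label{thm:dense}
There is a randomized algorithm for online topological ordering that is always correct and takes $O(n^2)$ expected total time on every fixed edge sequence. It stores the order explicitly and compares two vertices in $O(1)$ time.
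\end{theorem}

The bound is optimal as a function of $n$, since there may be $n(n-1)/2$ insertions.

\section{An Almost-Linear-Time Algorithm}\label{sec:sparse}

This section is independent of the previous ones and has its own notation. Let $M\ge n+m$ be sufficiently large. If $m$ is unknown, we double $M$ and start again whenever necessary. Let $d$ be an integer with $3\le d\le\log^{1/42}M$. We use three known deterministic results, in which
\[
\gamma=e^{\Theta(\log^{20/21}M\log\log M)}\qquad\text{and}\qquad\kappa=e^{\Theta(\log^{167/168}M\log\log M)}
\]
are integers and the number of operations is polynomial in $M$.

\medskip\noindent\textbf{Shortest paths} \cite[Theorem 1]{Li}. In a graph with $N$ vertices and edges, integer weights at least $-W$, and no negative cycle, single-source distances can be computed in $\tilde O(N\log(NW))$ time.

\medskip\noindent\textbf{Sparsifier} \cite[Theorem 1.1]{KMP}. Let $J$ be an undirected graph with $O(M)$ vertices and edges, whose positive lengths are within a factor $M^{O(d)}$ of each other. Under insertions and deletions of edges of $J$ and of members of a terminal set $A$, one can maintain a graph $H$ with at most $(|A|+1)\gamma$ vertices and edges such that
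\[
\dist_J(u,v)\le\dist_H(u,v)\le\gamma\,\dist_J(u,v)\qquad(u,v\in A).
\]
Initialization takes $O(M\gamma)$ time, and each update takes at most $\gamma$ time.

\medskip\noindent\textbf{Solver} \cite[Definition 3.7 and Theorem 3.8]{CKLMP}. We state the case in which each gradient is minus the length, the quality is $q\in[1/M,1/100]$, the step size is $q^2/100$, and the accuracy is $q/100$. Consider a graph with at most $M$ edges and lengths $\ell_e\in[1/M,M^5]$. Circulations may take negative values, and $\|z\|=\sum_e\ell_e|z_e|$. The solver implicitly maintains a circulation $f$. One may insert an edge with zero flow, change the length of an edge just reported, or call \textsc{ApplyCycle}. This call does one of two things.
\begin{itemize}
\item It \emph{succeeds}: it adds to $f$ a circulation $z$ with $\sum_e\ell_ez_e\ge q\|z\|$ and $q^2/100\le\|z\|\le q/100$, and reports some edges with their flows. Afterwards every $f_e$ is within $q/(100\ell_e)$ of its last reported value (initially $0$).
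\item It \emph{fails}, and certifies that $\sum_e\ell_ez_e\le\kappa q\|z\|$ for every circulation $z$.
\end{itemize}
The first $t$ operations report at most $t$ edges and take $O((M+t)\kappa)$ time.

\subsection{Algorithm}

A \emph{constraint} $(u,v,g,w)$ has two variables $u,v$, an offset $g$, and a tolerance $w>0$. A function $y$ is an \emph{$\alpha$-solution} of a set of constraints if $|y(v)-y(u)-g|\le\alpha w$ for each of them. The set is \emph{feasible} if it has a $1$-solution. Form a graph with an arc $u\to v$ of weight $g+w$ and an arc $v\to u$ of weight $w-g$ for each constraint. The set is feasible exactly when this graph has no negative cycle, and one shortest path computation then gives a $1$-solution. In Section~\ref{sec:pot} we prove the following.

\begin{theorem}\label{thm:pot}
Let $\alpha=M^{1/d}\gamma^{2d}$. Consider an initially empty set of at most $M$ constraints on at most $M$ variables, with integer offsets and tolerances of magnitude $M^{O(1)}$. Suppose that it undergoes $t\le M^{O(1)}$ insertions and deletions and is always feasible. An $\alpha$-solution $\phi$ can be maintained deterministically in $(M+t)M^{3/d}\gamma^{O(d)}$ total time. Any value $\phi(v)$ can be evaluated in $d^{O(d)}$ worst-case time, without changing the data structure.
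\end{theorem}

Run the solver on $G$ with $q=1/(4\alpha\kappa)$. Put $x_e=1+f_e$ and $\lambda(x)=1/x+1/x^2$. The constraint of an edge $e=(u,v)$ is
\[
\bigl(u,\;v,\;g_e,\;\lceil g_e/(4\alpha)\rceil\bigr),\qquad\text{where }g_e=M^3\ell_e.
\]
A new edge is handled as follows.
\begin{enumerate}
\item Insert it into the solver with length $\lambda(1)=2$.
\item Call \textsc{ApplyCycle} until it fails. Whenever an edge $e$ is reported, set $\ell_e$ to $\lambda(x_e)$ rounded up to a multiple of $M^{-3}$.
\item In the structure of Theorem~\ref{thm:pot}, delete the constraints of all edges reported in Step~2. Then insert the current constraints of these edges and of the new edge.
\end{enumerate}
The order $T$ sorts the vertices by $\phi$ and breaks ties by vertex number.

\medskip\noindent\textbf{The idea behind the algorithm.}
Step~2 is an interior point method in the style of \cite{CKLPPS,BLS,CKLMP}. As in \cite{Liu}, duality shows that when it stops, some vertex potential rises by about $\ell_e$ along every edge $e$. The new ingredient is Theorem~\ref{thm:pot}, which recovers such a potential. It solves a smaller problem on a sparsifier and extends the answer to all vertices. The extension combines McShane's formula~\cite{McShane} with a Whitney-type cover (compare \cite{LN}), so that each value depends on only $O(d^2)$ values of the smaller problem.

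\subsection{Data Structures}\label{sec:pot}

Let $k=\lceil\gamma^2M^{1/d}\rceil$ and $N_i=M^{1-i/d}$. The structure has levels $i=0,1,\dots$, and level $0$ holds the input. Level $i$ holds a feasible set of at most $N_i$ constraints whose numbers are multiples of $M^{-i}$, and it provides an $\alpha_i$-solution $\phi_i$. The last level is the first with $N_i\le k$, so there are at most $d$ levels. The last level recomputes a $1$-solution after every update and has $\alpha_i=1$. Every other level works in phases of $\lceil N_i/k\rceil$ updates.

\medskip\noindent\textbf{Phases and terminals.}
The constraints present at the start of a phase are \emph{old}, and later ones are \emph{new}. At the start we compute a $1$-solution $y_0$, which is $0$ on unused variables. Let $J_0$ be the undirected graph on the variables with an edge $uv$ of length $w$ for each old constraint $(u,v,g,w)$. Let $J$ be its subgraph of constraints not yet deleted. We write $\dist_0$ and $\dist$ for distances in $J_0$ and $J$.

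For each non-isolated vertex of $J_0$ we list its $k$ nearest vertices, or its whole component if that is smaller. Dijkstra's algorithm, restricted to the $k$ nearest neighbors of each vertex, does this in $\tilde O(N_ik^2)$ total time. As in \cite{RTZ}, we greedily choose a set $A$ of $O((N_i/k)\log M)$ \emph{terminals} that meets every list of length $k$. During the phase, both variables of every inserted or deleted constraint are added to $A$.

Let $p(v)$ be a terminal nearest to $v$ in $J_0$, and let $r(v)=\dist_0(v,A)$, which may be infinite. Let $r_0(v)$ be the initial value of $r(v)$. The list of $v$ contains all vertices at distance less than $r_0(v)$, and it always contains a nearest terminal if $r(v)<\infty$. So we maintain $p$ and $r$ by visiting the lists that contain each new terminal. This takes $\tilde O(N_ik)$ time per phase. Since both ends of a deleted edge are terminals,
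\begin{equation}\label{eq:same}
\dist_0(x,v)\le r(x)\quad\Longrightarrow\quad\dist(x,v)=\dist_0(x,v).
\end{equation}
In particular, $\dist(v,p(v))=r(v)$.

\medskip\noindent\textbf{The next level.}
We maintain a sparsifier $H$ of $J$ with terminals $A$. One sparsifier structure serves all phases of a level, and it is reloaded by $O(N_i)$ updates between phases. Level $i+1$ holds the following constraints.
\begin{itemize}
\item For each edge $uv$ of $H$ of length $l$, the constraint $(u,v,0,w)$, where $w$ is the least positive multiple of $M^{-i-1}$ that is at least $2l$. We omit edges longer than $\gamma$ times the total length of $J_0$, as no shortest path between terminals uses them.
\item For each new constraint $(u,v,g,w)$, the constraint $(u,v,g-y_0(v)+y_0(u),w)$.
\end{itemize}
Changes are passed to level $i+1$ after each update or reload is complete, with all deletions before all insertions.

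\begin{lemma}\label{lem:next}
Level $i+1$ is always feasible and has at most $N_{i+1}$ constraints. Put $\psi=\phi_{i+1}$ and $\Lambda=3\gamma\alpha_{i+1}$. Then $|\psi(u)-\psi(v)|\le\Lambda\,\dist(u,v)$ for all terminals $u,v$.
\end{lemma}
\begin{proof}
The number of constraints, and also the number of vertices of $H$, is $O(\gamma(N_i/k)\log M)$, which is at most $N_{i+1}$. In particular, $2M$ variable names suffice at every level.

Let $y$ be a $1$-solution at level $i$, and put $z=y-y_0$. Along an edge of $J$, $z$ changes by at most twice its length. So $|z(u)-z(v)|\le2\,\dist_H(u,v)$ for terminals $u,v$. Define $z'(x)=\min_{u\in A}(z(u)+2\,\dist_H(u,x))$, and let $z'=0$ on components of $H$ without terminals. This function satisfies the constraints of the first kind. It agrees with $z$ on $A$, so it also satisfies those of the second kind. Intermediate sets are feasible because deletions come first.

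A shortest path of $H$ between distinct terminals has at most $M$ edges. Its tolerances sum to at most $2\gamma\,\dist(u,v)+M^{-i}\le3\gamma\,\dist(u,v)$.
\end{proof}

\medskip\noindent\textbf{Clusters.}
Let $s=d^2$, $\rho=\lceil2M^{1/s}\rceil$, and $\beta=\rho\lceil\log_24M\rceil$. A \emph{scale} is a power of two between $M^{-i}/6$ and the total length of $J_0$. At the start of a phase we apply the next lemma to every scale. Its proof is the usual ball growing argument~\cite{LS}.

\begin{lemma}\label{lem:cover}
For a scale $D$, the non-isolated vertices $v$ with $r_0(v)\ge3D$ can be partitioned into clusters with the following properties in $J_0$. Each cluster lies within distance $D$ of one of its members, called its leader. Each vertex is within distance $D/(2\beta)$ of at most $s$ clusters. The clusters and these distances can be found in $\tilde O(N_ik)$ time.
\end{lemma}
\begin{proof}
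We run $s$ rounds. In a round, let $U$ start as the set of vertices still to be clustered. While $U\ne\emptyset$, pick $c\in U$ and put $U_j=\{x\in U:\dist_0(c,x)\le jD/\beta\}$. Take the least $j\ge0$ with $|U_{j+1}|\le(1+1/\rho)|U_j|$. We have $j<\beta$, since $(1+1/\rho)^\beta>2M$. Make $U_j$ a cluster with leader $c$, and remove $U_{j+1}$ from $U$.

A round leaves at most a $1/\rho$ fraction of its vertices unclustered, and $\rho^s>2M$, so none remain at the end. Clusters of one round are more than $D/\beta$ apart, so a vertex is within $D/(2\beta)$ of at most one of them. Every distance needed is at most $D$ and starts at a vertex with $r_0\ge3D$. It is therefore in the list of that vertex.
\end{proof}

A cluster $C$ of scale $D$ with leader $c$ is \emph{active} while $2D\le r(c)\le7D$. Put $b=144\beta+4$. For active clusters $C$ and terminals $u$, define
\[
F_C(v)=\psi(p(c))+b\Lambda\,\dist(v,C),\qquad F_u(v)=\psi(u)+b\Lambda\,\dist(v,u).
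\]
Let $F(v)$ be the minimum of all these terms if $r(v)<\infty$, and $0$ otherwise. We set $\phi_i=y_0+F$.

\begin{lemma}\label{lem:ext}
We have $F=\psi$ on $A$, and $F$ changes by at most $b\Lambda w$ along an edge of $J$ of length $w$. If $0<r(v)<\infty$, then the minimum defining $F(v)$ is attained by an active cluster $C$ whose scale $D$ satisfies
\begin{equation}\label{eq:cand}
r(v)/9<D<2r(v)\qquad\text{and}\qquad\dist_0(v,C)\le D/(2\beta).
\end{equation}
At most $5s$ active clusters satisfy (\ref{eq:cand}), and each of them has $\dist(v,C)=\dist_0(v,C)$.
\end{lemma}
\begin{proof}
The bound along an edge holds for each term and hence for the minimum. Note that $r$ is finite at both ends of an edge or at neither.

Let $r(v)<\infty$, and let $C$ be active with $\delta=\dist(v,C)<\infty$. By (\ref{eq:same}) applied at $c$, we have $\dist(c,v)\le D+\delta$, and so $|r(c)-r(v)|\le D+\delta$. Since $C$ is active,
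\begin{equation}\label{eq:scale}
D\le r(v)+\delta\qquad\text{and}\qquad r(v)\le8D+\delta.
\end{equation}
Consequently
\[
\dist(p(c),p(v))\le r(c)+(D+\delta)+r(v)\le2r(v)+2(D+\delta)\le4r(v)+4\delta.
\]
Lemma~\ref{lem:next} now gives
\begin{equation}\label{eq:term}
|F_C(v)-\psi(p(v))-b\Lambda\delta|\le4\Lambda(r(v)+\delta).
\end{equation}
The same bound holds for $F_u(v)$ with $\delta=\dist(v,u)$, because $\dist(u,p(v))\le\delta+r(v)$. If $v$ is a terminal, every term is thus at least $\psi(v)=F_v(v)$. Hence $F(v)=\psi(v)$.

Now let $r(v)>0$, and take the scale $D'$ with $3D'\le r(v)<6D'$. Since $r_0(v)\ge r(v)$, some cluster of this scale contains $v$. Its leader is within $D'$ of $v$, so it is active. By (\ref{eq:term}), $F(v)\le\psi(p(v))+4\Lambda r(v)$. By (\ref{eq:term}) again, a minimizing term has $(b-4)\delta\le8r(v)$, that is, $\delta\le r(v)/(18\beta)$. This excludes terminals, for which $\delta\ge r(v)$. For a minimizing cluster, (\ref{eq:scale}) gives $r(v)/9<D<2r(v)$, and then $\dist_0(v,C)\le\delta\le D/(2\beta)$.

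The range in (\ref{eq:cand}) contains at most five scales, so Lemma~\ref{lem:cover} bounds the number of clusters by $5s$. Every member $x$ of an active cluster has $r(x)\ge D$. Applying (\ref{eq:same}) to the member nearest to $v$ proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
By Lemma~\ref{lem:ext}, the error of $\phi_i$ is at most $(1+b\Lambda)w$ on an old constraint and at most $\alpha_{i+1}w$ on a new one. So we may take $\alpha_i=1+3b\gamma\alpha_{i+1}\le M^{1/d^2}\gamma^2\alpha_{i+1}$. This gives $\alpha_0\le\alpha$.

Offsets and tolerances grow by a factor $M^{O(1)}$ per level. The proof of Lemma~\ref{lem:ext} shows that $|F(v)-\psi(p(v))|\le4\Lambda r(v)$. Thus all offsets, tolerances, and values are multiples of $M^{-d}$ of magnitude $M^{O(d)}$. They fit in $O(d)$ words, and there are $O(d\log M)$ scales.

We store with $r(v)$ the five relevant scales. By Lemma~\ref{lem:ext}, $\phi_i(v)$ is then found with $O(s)$ arithmetic operations and at most $5s$ evaluations of $\phi_{i+1}$. So an evaluation of $\phi_0$ takes $d^{O(d)}$ time. Updates never evaluate $\psi$.

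A phase costs $\tilde O(N_ik^2)$ time at its own level and passes $O(\gamma(N_i/k)\log M)$ updates to the next. The first phase starts with no constraints, and we charge every later phase to the updates of the phase before it. Each update is thus charged $\tilde O(k^3)$ time and at most $\gamma^2$ updates of the next level. The total is $(M+t)k^3\gamma^{O(d)}$, as claimed.
\end{proof}

\subsection{Correctness and Runtime}

\begin{lemma}\label{lem:steps}
All lengths stay in $[1/M,M^5]$, and \textsc{ApplyCycle} succeeds $O(q^{-3}M\log M)$ times in total.
\end{lemma}
\begin{proof}
Let $h(x)=1/x-\ln x$, so that $h'=-\lambda$, and let $\Phi=\sum_eh(x_e)$. Inserting an edge adds $1$ to $\Phi$. We show by induction that $0<x_e\le M$, that the lengths stay in range, and that each success lowers $\Phi$ by at least $q^3/200$.

Consider a success that adds $z$. Let $\bar x_e$ be the last reported value of $x_e$ before it. Since $\ell_e\ge1/\bar x_e$, both $|x_e-\bar x_e|$ and $|z_e|$ are at most $q\bar x_e/100$. Hence every $x$ between $x_e$ and $x_e+z_e$ is positive and within $q\bar x_e/50$ of $\bar x_e$. Rounding changed $\lambda(\bar x_e)$ by a factor of at most $1+M^{-2}$, so $|\lambda(x)-\ell_e|\le q\ell_e/2$. By the mean value theorem, the change in $\Phi$ is at most
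\[
-\sum_e\ell_ez_e+\frac q2\|z\|\le-\frac q2\|z\|\le-\frac{q^3}{200}.
\]

Each edge leaves some prefix of a topological order of $G$, and no edge enters that prefix. The flows on the leaving edges sum to zero and all exceed $-1$. Thus $x_e\le M$, which gives $\lambda(x_e)\ge1/M$ and $h(x_e)\ge-\ln M$. Since $\Phi\le M$, we also get $1/x_e=O(M\log M)$, so the new lengths are at most $M^5$. Finally, $\Phi\ge-M\ln M$ bounds the number of successes.
\end{proof}

\begin{lemma}\label{lem:dual}
The set of constraints is always feasible. After Step~3, $\phi(u)<\phi(v)$ for every edge $(u,v)$ of $G$.
\end{lemma}
\begin{proof}
Suppose that the constraints defined by the lengths at the end of Step~2 are infeasible. Then their graph has a simple negative cycle. It does not use both arcs of one constraint, since these form a cycle of positive weight. Let $z_e=1$ if the cycle traverses $e$ backward, $z_e=-1$ if it traverses $e$ forward, and $z_e=0$ otherwise. Then $z$ is a circulation, and the weight of the cycle is at least $M^3(\|z\|/(4\alpha)-\sum_e\ell_ez_e)$. So $\sum_e\ell_ez_e>\kappa q\|z\|$, which contradicts the failure of \textsc{ApplyCycle}. Every intermediate set in Step~3 is contained in the previous feasible set or in the new one.

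For an edge $e=(u,v)$ we have $g_e\ge M^2\ge4\alpha$, so its tolerance is at most $g_e/(2\alpha)$. Since $\phi$ is an $\alpha$-solution, $\phi(v)-\phi(u)\ge g_e/2>0$.
\end{proof}

\begin{theorem}\label{thm:sparse}
For every fixed $\epsilon>0$ there is a deterministic algorithm for online topological ordering with total time $O((n+m)^{1+\epsilon})$ that evaluates the label of a vertex, and hence compares two vertices, in $O(1)$ worst-case time. There is also one with total time $(n+m)^{1+o(1)}$ and $O(\log n)$ time per comparison.
\end{theorem}
\begin{proof}
In the allowed range of $d$ we have $\gamma^{O(d)}\kappa^{O(1)}=M^{o(1)}$. Hence $1/q=M^{1/d+o(1)}\le M$, as the solver requires. Correctness is Lemma~\ref{lem:dual}. By Lemma~\ref{lem:steps} there are $M^{1+3/d+o(1)}$ solver operations and constraint updates. By Theorem~\ref{thm:pot} the total time is $M^{1+6/d+o(1)}$, and a label is evaluated in $d^{O(d)}$ time. For the first claim take $d=\max\{3,\lceil7/\epsilon\rceil\}$. For the second, take $d$ to be a small constant multiple of $\log\log M/\log\log\log M$, and note that $\log M=O(\log n)$.
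\end{proof}

\section{Concluding Remarks}

Theorem~\ref{thm:dense} determines the expected complexity of online topological ordering as a function of $n$. Theorem~\ref{thm:sparse} determines it up to a factor $n^{o(1)}$ at every density. By running the second algorithm for $n^2$ steps and then switching to the first, we get expected total time $O(\min\{n^2,(n+m)^{1+o(1)}\})$.

Two questions remain open. The $O(n^2)$ bound uses randomness and assumes that the edge sequence does not depend on it; we do not know a deterministic algorithm with this bound. The almost-linear-time algorithm evaluates labels on request; we do not know whether the order can be stored as an explicit list within the same time.

\end{document}
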